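\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{\emph{Proof.} }{ \rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\e}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Quasi-isometric embeddings of certain symmetric spaces of equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the quasi-isometric embeddings of $SL_{n+1}(\R)/SO(n+1)$ into $Sp_{2n}(\R)/U(n)$ for all $n\geq 2$. Up to isometries and bounded error there is only one, the map found by Fisher and Whyte. The case $n=2$ answers a question of theirs. Together with their rigidity theorem, this determines all quasi-isometric embeddings between irreducible split symmetric spaces of the same rank $n\geq 5$. For a non-split target we construct embeddings that depend on an arbitrary Lipschitz function.
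\end{abstract}

\section{Introduction}

In \cite{KLe} Kleiner and Leeb proved that a quasi-isometry of an irreducible symmetric space of non-compact type and rank at least two is a bounded distance from an isometry (see also \cite{EF}). The analogous statement for embeddings is false, even when the two ranks agree. A symmetric space can be identified with the solvable group $AN$ of an Iwasawa decomposition, and Fisher and Whyte \cite{FW} observed that an injective homomorphism between two such groups is a quasi-isometric embedding. They call it an \emph{$AN$-map}. For each $n\geq 2$ they found an $AN$-map
$$f_0:X_n=SL_{n+1}(\R)/SO(n+1)\longrightarrow Y_n=Sp_{2n}(\R)/U(n),$$
although there is no totally geodesic embedding. They asked for a classification of the quasi-isometric embeddings $X_2\to Y_2$, and considered it unlikely that $AN$-maps are the only ones. For reducible domains, embeddings far from all $AN$-maps do exist \cite{FW,N}.

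We give the classification for every $n$. A quasi-isometric embedding $f:X_n\to Y_n$ induces a boundary map $\phi$ from proper non-zero subspaces of $\R^{n+1}$ to isotropic subspaces of $\R^{2n}$ (see Section \ref{boundary}), and we first put $\phi$ in a normal form. A Lagrangian in $\R^{2n}$ is the same as a pair $[\Lambda,q]$, where $\Lambda\subset\R^n$ is a subspace and $q$ is a quadratic form on $\Lambda$ (see Section \ref{coords}). Give $\R^{n+1}$ the coordinates $(t,x_1,\ldots,x_n)$ and let $\pi(t,x)=x$. When $\pi$ is injective on a subspace $W$, identify $W$ with $\pi W$ and set
$$\phi_0(W)=[\,\pi W,\ tx_1|_W\,].$$

\begin{prop}\label{normal}
Let $n\geq2$ and let $f:X_n\to Y_n$ be a quasi-isometric embedding. After composing $f$ with isometries of $X_n$ and $Y_n$, we have $\phi=\phi_0$ on an open dense subset of each Grassmannian.
\end{prop}

The boundary map on these sets determines $f$, and so we obtain our main result.

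\begin{thm}\label{main}
Let $n\geq 2$ and let $f:X_n\to Y_n$ be a quasi-isometric embedding. Then there are isometries $g$ of $X_n$ and $g'$ of $Y_n$ such that $f$ is a bounded distance from $g'\circ f_0\circ g$. The bound depends only on $n$ and the constants of $f$.
\end{thm}

Part of the proof parallels an idea of Dymarz and Peng \cite{DP}. They consider boundary maps compatible with one dilation. By summing along fine chains they show that such a map is triangular with respect to the growth rates of the dilation, and they then remove the dependence of its coefficients on the leaf. We obtain a triangular form from Lyapunov exponents, for all the dilations in $A$ at once. The resulting flags cut out the individual root directions, and independence of the leaf becomes a commutator relation. Chain sums carry this information out to the boundary.

Theorem \ref{main} treats the main case that the rigidity theorem of \cite{FW} leaves open for split groups, and leads to the following statement.

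\begin{thm}\label{split}
Let $X$ and $Y$ be the symmetric spaces of two split simple real Lie groups of the same rank $n\geq5$. Every quasi-isometric embedding $X\to Y$ is a bounded distance from an $AN$-map. This map is either totally geodesic or, up to isometries and scaling, equal to $f_0$.
\end{thm}

We do not classify the embeddings for the remaining pairs of small rank or for non-split groups. Irreducibility alone does not force a similar answer: Proposition \ref{example} gives embeddings of $X_2$ into an irreducible space of rank two that are far from every $AN$-map.

\subsection{Outline}
Section \ref{two} constructs the boundary map and shows that it takes almost every flag to a chain of adjacent Lagrangians. Section \ref{three} proves Proposition \ref{normal} and Theorem \ref{main}. There the case $n=2$ is the hardest and needs a separate topological argument. Section \ref{four} contains Theorem \ref{split} and the non-split example.

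\section{The map $f$ and its boundary values}\label{two}

Throughout, $X=X_n$, $G=SL_{n+1}(\R)=KAN$, and $Y$ is an irreducible symmetric space of non-compact type and rank $n$. The base points are $o$ and $o'$, and the Tits buildings are $\partial X$ and $\partial Y$. After moving $f:X\to Y$ a controlled distance, we may assume that
\begin{equation}\label{qi}
\kappa^{-1}d(x,y)-\kappa\leq d(f(x),f(y))\leq\kappa\, d(x,y).
\end{equation}
A property is \emph{generic} if it holds on a countable intersection of open dense sets. We often use the Kuratowski--Ulam theorem: a generic property in a fiber bundle is generic in a generic fiber.

\subsection{Lagrangians in coordinates}\label{coords}

Write $\R^{2n}=\R^n\oplus(\R^n)^*$. Every Lagrangian has a unique expression
$$[\Lambda,q]=\{(x,\eta): x\in\Lambda,\ \eta|_\Lambda=q(x,\cdot)\}.$$
The function $\delta(L,L')=n-\dim (L\cap L')$ is lower semicontinuous, and solving the equations of the intersection gives
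\begin{equation}\label{delta}
\delta([\Lambda,q],[\Lambda',q'])=\dim(\Lambda+\Lambda')-\dim(\Lambda\cap\Lambda')+\mathrm{rank}\,(q-q')|_{\Lambda\cap\Lambda'}.
\end{equation}
We call $L$ and $L'$ \emph{adjacent} if $\delta(L,L')=1$. The symplectic group can move any Lagrangian to $[0,0]$. The stabilizer of $[0,0]$ acts through $GL_n(\R)$ and by adding a fixed quadratic form on $\R^n$.

The Cartan subspace of $Y_n$ is $\R^n$, with roots $\pm e_i\pm e_j$ and $\pm2e_i$. For $p=2,\infty$ the norm $\|\cdot\|_p$ defines an invariant metric $d_p$ on $Y_n$, and $d_2=d$. The Lagrangian vertices of $\partial Y_n$ are the directions $(\pm1,\ldots,\pm1)$, that is, those with $\|\cdot\|_2=\sqrt n\,\|\cdot\|_\infty$. The Tits angle between two of them has cosine $1-2\delta/n$. If $L$ and $L'$ are adjacent, their midpoint is the vertex $L\cap L'$.

\subsection{The boundary map}\label{boundary}

For a finite subcomplex $\Sigma$ of either building, let $V(\Sigma)$ be the union of the rays from the base point to $\Sigma$. A \emph{quasiflat} is the image of a map $\R^n\to Y$ satisfying (\ref{qi}). We use three known results, in which $D$ depends only on $Y$ and $\kappa$.

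\begin{itemize}
\item[(F1)] A quasiflat $Q$ is at finite Hausdorff distance from $V(\Sigma_Q)$, where $\Sigma_Q$ is a union of at most $D$ chambers \cite{KLe,EF}.
\item[(F2)] Two quasiflats at finite Hausdorff distance are at Hausdorff distance at most $D$. This is the Morse lemma of Kleiner and Lang \cite{KLa}; see \cite{LS} when one of them is a flat.
\item[(F3)] Given $\e,r_0>0$ there is $r=r(Y,\kappa,\e,r_0)$ with the following property. If $d(o',Q)\leq r_0$, $y\in Q$ and $d(o',y)\geq r$, then $d(y,V(\Sigma_Q))\leq\e\, d(o',y)$. This is asymptotic conicality \cite[Section 8]{KLa}.
\end{itemize}

Any two chambers lie in an apartment, so $V(\Sigma_1\cap\Sigma_2)$ is the coarse intersection of $V(\Sigma_1)$ and $V(\Sigma_2)$. Each simplex of $\partial X$ is the intersection of two apartments, and $f$ preserves coarse intersections. Hence (F1) assigns to every finite subcomplex $\Sigma\subset\partial X$ a unique finite subcomplex $f_*\Sigma\subset\partial Y$ such that $f(V(\Sigma))$ is at finite Hausdorff distance from $V(f_*\Sigma)$. The operation $f_*$ commutes with unions and intersections.

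Up to a bounded additive error, $V(\Sigma)$ is isometric to the Euclidean cone on $\Sigma$. So along a subsequence of any sequence of scales tending to infinity, the rescalings of $f$ converge to a bilipschitz homeomorphism
\begin{equation}\label{cone}
h:\mathrm{Cone}(\Sigma)\to\mathrm{Cone}(f_*\Sigma).
\end{equation}
It fixes the apex and respects subcomplexes. In particular $f_*$ takes a vertex $v$ to a vertex $\phi(v)$, and $\phi$ is injective. If $n=2$, then $f_*$ takes each edge to an arc, and the union of these arcs is an embedded subdivision of the graph $\partial X$.

\begin{lemma}\label{cont}
The number of chambers of $f_*\partial F$ is a lower semicontinuous function of the flat $F\subset X$. For each $k$, the map $\phi$ is continuous on an open dense subset $U_k$ of the Grassmannian of $k$-planes in $\R^{n+1}$.
\end{lemma}
\begin{proof}
Let $F_j\to F$, let $c'$ be a chamber of $f_*\partial F$, and let $\e>0$ be small. For large $R$, the point at distance $R$ on the central ray of $V(c')$ is within $\e R$ of $f(F)$. For large $j$ it is within $2\e R$ of $f(F_j)$, and so by (F3) it is within $4\e R$ of $V(c_j')$ for some chamber $c_j'$ of $f_*\partial F_j$. The angle at $o'$ between the central ray and $V(c'_j)$ is then $O(\e)$. Thus every chamber of $f_*\partial F$ is a limit of chambers of $f_*\partial F_j$. This proves the first claim.

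The number of chambers is bounded, so it is locally constant on an open dense set $\mathcal O$ of flats. Let $U_k$ consist of the $k$-planes that occur as vertices of these flats. Given $v\in U_k$, we can find $F,F'\in\mathcal O$ with $\partial F\cap\partial F'=\{v\}$, because $\mathcal O$ is open. If $g_j\to1$ in $G$, then by counting, \emph{all} chambers of $f_*\partial(g_jF)$ approach chambers of $f_*\partial F$. The same holds for $F'$. So $\phi(g_jv)$ can accumulate only in $f_*\partial F\cap f_*\partial F'=\{\phi(v)\}$.
\end{proof}

When $n=2$ and $Y=Y_2$, the edges at any vertex of either building form a circle. For an edge $c$ at $v$, let $\beta_v(c)$ be the edge of $f_*c$ at $\phi(v)$.

\begin{lemma}\label{panel}
If $n=2$ and $Y=Y_2$, then $\beta_v$ is a homeomorphism of circles for every vertex $v$.
\end{lemma}
\begin{proof}
The map is injective, so it is enough to prove continuity. Choose geodesics ending at $v$ and at $\phi(v)$, with transvections $\tau_t$ and $\tau_t'$. Their parallel sets have the form $\R\times\HH^2$, and the two circles are the boundaries of the factors $\HH^2$. For suitable $t_j,t_j'\to\infty$ the maps $\tau'_{-t_j'}f\tau_{t_j}$ converge to a map $f_\infty$ satisfying (\ref{qi}).

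Let $\gamma\subset\HH^2$ join $c_1$ to $c_2$, and let $\gamma'$ join $\beta_v(c_1)$ to $\beta_v(c_2)$. These two edges are the only edges of $f_*\partial(\R\times\gamma)$ at $\phi(v)$. So there is $r$ such that, for each $x\in\R\times\gamma$, the point $f(\tau_tx)$ is within $r$ of $\R\times\gamma'$ for large $t$. Hence $f_\infty(\R\times\gamma)$ lies within $r$ of $\R\times\gamma'$. A quasi-isometric embedding of $\R^2$ in itself is coarsely onto, so by (F2) the two sets have Hausdorff distance at most $D$.

Now let $\gamma_j\to\gamma$, keeping the endpoint $c_1$ fixed. By the above, each point of $\gamma'$ is eventually within $2D+1$ of $\gamma_j'$. So the other endpoint of $\gamma_j'$ tends to $\beta_v(c_2)$.
\end{proof}

\subsection{Triangular form along the root groups}\label{roots}

In this subsection $Y$ is the symmetric space of any split simple Lie algebra $\fg'$ of rank $n$, with Cartan subspace $\fa'$. Put $G'=\mathrm{Aut}(\fg')$, and let $S'\subset G'$ be an Iwasawa subgroup, which acts simply transitively on $Y$. Write $S=AN$, let $\fa$ be the Lie algebra of $A$, and let $N_\alpha\subset N$ be the group of a positive root $\alpha$.

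Let $\Omega$ be the compact space of maps $\omega:X\to Y$ that satisfy (\ref{qi}) and $\omega(o)=o'$. Define $c(\omega,g)\in S'$ by $c(\omega,g)o'=\omega(go)$. Then $\omega g=c(\omega,g)^{-1}\circ\omega\circ g$ is a continuous right action of $G$, and
$$c(\omega,g_1g_2)=c(\omega,g_1)\,c(\omega g_1,g_2).$$
Invariant measures on such spaces were used by Shalom \cite{Sh}. Our use of Lyapunov exponents goes back to Margulis \cite{M}, and the commutator argument is in the spirit of \cite{EK}.

Fix an ergodic $S$-invariant probability measure $\mu$ on $\Omega$. Identities below hold almost everywhere for each fixed choice of group elements. The notation $o(t)$ refers to convergence in probability.

\begin{prop}\label{closed}
There is a linear isomorphism $\ell:\fa\to\fa'$ with the following properties.
\begin{enumerate}
\item For each $H\in\fa$, the Cartan projection of $c(\cdot,e^{tH})$ is $t\ell(H)+o(t)$ modulo the Weyl group.
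\item Identify $\fa$ with $\fa'$ by $\ell$. Then every positive root of $X$ is a root of $Y$. Moreover, if a sum of two positive roots of $X$ is a root of $Y$, then it is a root of $X$.
\end{enumerate}
\end{prop}
\begin{proof}
By the Mautner phenomenon, $A$ acts ergodically. Apply the multiplicative ergodic theorem successively to a basis of $\fa$. This gives a measurable $A$-equivariant splitting of $\fg'$, indexed by finitely many $\chi\in\fa^*$, such that $c(\cdot,e^{tH})$ multiplies norms in the $\chi$-summand by $e^{t\chi(H)+o(t)}$. Comparing growth rates shows that the splitting is a Lie algebra grading. Derivations of $\fg'$ are inner, so it is the weight decomposition of a linear map $\ell_\omega:\fa\to\fg'$.

Each $\ell_\omega$ is conjugate to one of finitely many maps into $\fa'$. By ergodicity $\ell_\omega=g(\omega)\ell$ for a fixed $\ell$ and a measurable $g:\Omega\to G'$. The cocycle $b(\omega,s)=g(\omega)^{-1}c(\omega,s)g(\omega s)$ then satisfies
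\begin{equation}\label{osel}
b(\cdot,e^{tH})=e^{t\ell(H)}m_t,\qquad \log\|m_t^{\pm1}\|=o(t),
\end{equation}
where $m_t$ centralizes $\ell(\fa)$. This gives the first claim, and (\ref{qi}) shows that $\ell$ is injective. The centralizer of $\ell(\fa)=\fa'$ is therefore an abelian group $T'$, which acts on each root space by scalars.

\step{Triangular form.} Let $x\in N_\alpha$, let $\alpha(H)\geq0$, and put $a_t=e^{tH}$. We have
$$b(\omega,x)=b(\omega,a_t)\,b(\omega a_t,a_t^{-1}xa_t)\,b(\omega x,a_t)^{-1},$$
and the middle factor is bounded in probability as $t\to\infty$. By (\ref{osel}), the block of $b(\cdot,x)$ that raises weights by $\lambda$ has norm at most $e^{t\lambda(H)+o(t)}$. So it vanishes if $\lambda(H)<0$. Letting $H$ vary, we see that only blocks with $\lambda\in\R_{\geq0}\alpha$ survive.

Split off the block diagonal part and take the logarithm of the rest. This gives $b(\cdot,x)\in N'_{\alpha'}T'$, where $\alpha'$ is the root of $Y$ positively proportional to $\alpha$ and $N'_{\alpha'}$ is its root group. If there is no such root, we take this group to be trivial.

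It follows that $b(\omega,s)=u(\omega,s)\,l(\omega,s)$ for all $s\in S$. Here $l$ is a cocycle into $T'$, and $u$ takes values in the unipotent group whose roots lie in the cone spanned by the positive roots of $X$. Let $S$ act on measurable functions with values in that group by
$$(s\cdot\xi)(\omega)=l(\omega,s)\,\xi(\omega s)\,l(\omega,s)^{-1}.$$
Writing $u(s)=u(\cdot,s)$, we have
\begin{equation}\label{crossed}
u(s_1s_2)=u(s_1)\,(s_1\cdot u(s_2)),\qquad u(A)=1.
\end{equation}

\step{Independence of the leaf.} Let $x\in N_\alpha$ and $y\in N_\beta$ with $\alpha\neq\beta$. Then $yx=xw$ with $w\in N_\beta N_{\alpha+\beta}$, so
$$u(y)\,(y\cdot u(x))=u(x)\,(x\cdot u(w)).$$
Both $u(y)$ and $x\cdot u(w)$ take values in the group whose roots lie in $\R_{\geq0}\alpha+\R_{>0}\beta$. That group is normalized by $N'_{\alpha'}$ and meets it trivially. Hence $y\cdot u(x)=u(x)$.

Now (\ref{crossed}) gives $u(xyx^{-1})=u(x)u(y)u(x)^{-1}$ and also $u([x,y]y)=u([x,y])u(y)$. Therefore
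\begin{equation}\label{comm}
[u(x),u(y)]=u([x,y]).
\end{equation}

\step{The weights.} Let $\gamma$ be a positive root that is not simple. Elements of $N_\gamma$ are commutators of elements of other root groups, so they fix $u(N_\gamma)$ pointwise. Thus $u$ is a homomorphism on $N_\gamma$. Take $1\neq z\in N_\gamma$ and $a\in A$ with $aza^{-1}=z^2$. Then
\begin{equation}\label{double}
a^j\cdot u(z)=u(z^{2^j})=u(z)^{2^j}.
\end{equation}
Since $T'$ is abelian, the two exponential factors from (\ref{osel}) cancel in $l(\cdot,a^jza^{-j})$, and this element moves $o'$ by $o(j)$. On the set where $u(z)=1$, the same is then true of $c(\cdot,z^{2^j})$. But $d(o,z^{2^j}o)$ grows linearly in $j$. So by (\ref{qi}), $u(z)\neq1$ almost everywhere. Comparing growth rates in (\ref{double}) now gives $\gamma'=\gamma$.

In a split group, two non-trivial elements of non-proportional root groups fail to commute exactly when the sum of the roots is a root. In that case their commutator has a non-zero component for that sum. Apply this to (\ref{comm}) for adjacent simple roots $\alpha,\beta$ and $x,y\neq 1$. We find that $u(x)$ and $u(y)$ are non-trivial almost everywhere, and that $\alpha'+\beta'=\alpha+\beta$. Hence $\alpha'=\alpha$ for all positive roots. Finally, if the sum of two distinct positive roots is not a root of $X$, the right side of (\ref{comm}) is trivial, so the sum is not a root of $Y$.
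\end{proof}

Let $\alpha_1,\ldots,\alpha_n$ be the simple roots of $X$, and let $H_1,\ldots,H_n$ be the dual basis of $\fa$.

\begin{lemma}\label{ell}
If $Y=Y_n$ then, up to the Weyl group, $\ell(H_k)=\frac12(1,\ldots,1,-1,\ldots,-1)$ with $k$ positive entries.
\end{lemma}
\begin{proof}
In type $C_n$, if $\alpha$ is long and $\beta,\alpha+\beta$ are roots, then $\beta+(\alpha+\beta)$ is a root. This never happens in type $A_n$. So all positive roots of $X$ are short, except perhaps the highest root $\theta$.

Suppose that $\theta$ is short too. Then $A_n$ is a subsystem of the system $D_n$ of short roots, which forces $n=3$. But then $\alpha_1$ and $\alpha_3$ are orthogonal short roots of $C_3$, and their sum is a root. This contradicts Proposition \ref{closed}.

So we may take $\theta=2e_1$. For $k<n$, both $\alpha_1+\cdots+\alpha_k$ and its difference with $\theta$ are roots, so it has the form $e_1\pm e_j$. By linear independence the indices $j$ are distinct. After a signed permutation, $\alpha_1+\cdots+\alpha_k=e_1-e_{k+1}$, and the formula follows.
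\end{proof}

\subsection{Relating $\ell$ to $\phi$}

From now until Section \ref{four}, $Y=Y_n$ and $\ell$ is the map of Lemma \ref{ell}.

\begin{prop}\label{generic}
For almost every flag $c=(W_1\subset\cdots\subset W_n)$ the following hold.
\begin{enumerate}
\item Each $L_k=\phi(W_k)$ is a Lagrangian, and $L_k$ is adjacent to $L_{k+1}$.
\item Let $\sigma$ be a face of $c$. Suppose that the images of its vertices lie in an apartment and satisfy $\delta(L_j,L_k)=|j-k|$. Then $f_*\sigma$ is their convex hull.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $f\in\Omega$. Let $C\subset\fa$ be the chamber spanned by the $-H_k$, and let $C_R$ be its intersection with the ball of radius $R$. Let $\mu_R$ be the distribution of $fke^H$, where $k$ and $H$ are uniform in $K$ and $C_R$, and let $\mu$ be a limit point as $R\to\infty$.

Clearly $\mu$ is $A$-invariant. It is also $N$-invariant, by a standard argument. For $x\in N$ and $a=e^H$ with $H$ far from the walls of $C$, the element $axa^{-1}$ is close to $1$. Write it as $k_1p$ with $k_1\in K$ and $p\in AN^-$ close to $1$. Then $kax=kk_1a(a^{-1}pa)$, and $a^{-1}pa$ is again close to $1$.

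Consider the continuous functions
$$E_T(\omega)=\frac1T\max_{p=2,\infty}\ \max_{|H|\leq T}\Big|\,d_p(o',\omega(e^Ho))-\|\ell H\|_p\Big|,$$
which are bounded uniformly in $T$. Apply Proposition \ref{closed} and Lemma \ref{ell} to the ergodic components of $\mu$, using a finite net in the unit ball of $\fa$. This gives $\int E_T\,d\mu\to0$. We can therefore choose $T_j\to\infty$ and $R_j$ with $R_j/T_j\to\infty$ and $\sum_j\int E_{T_j}\,d\mu_{R_j}<\infty$. For almost every $k$, the mean of
$$\e_j(H)=E_{T_j}(fke^H)$$
over $C_{R_j}$ then tends to zero. Fix such a $k$, let $c$ be the chamber at infinity of $ke^Co$, and put $q(H)=f(ke^Ho)$. Let $h:C\to\mathrm{Cone}(f_*c)$ be a limit (\ref{cone}) at the scales $R_j$.

\step{Claim.} For $H,H'\in C$ near $0$ and $p=2,\infty$,
\begin{equation}\label{short}
d_p(hH,hH')\leq\|\ell(H-H')\|_p,\qquad d_p(0,hH)=\|\ell H\|_p.
\end{equation}

For the inequality we may take $H,H'$ in the interior of $C_1$. Divide the segment from $R_jH$ to $R_jH'$ into a chain of $O(R_j/T_j)$ steps of length at most $T_j$. Fix a small $\eta>0$ and translate the chain by a vector chosen uniformly in the ball of radius $\eta R_j$. At each point of the chain, the expected value of $\e_j$ is at most a constant depending on $\eta$ times its mean over $C_{R_j}$. So some translate $(P_i)$ has $\sum_i T_j\e_j(P_i)=o(R_j)$, and
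$$\sum_i d_p(qP_i,qP_{i+1})\leq R_j\|\ell(H-H')\|_p+o(R_j).$$
Let $j\to\infty$ and then $\eta\to0$.

For the equality, let $c'$ be a chamber of $f_*c$, and let $r:V(c')\to C$ be a coarse inverse of $q$. Preimages of unit balls under $r$ have bounded volume, and $\e_j$ varies by $O(1/T_j)$ on unit balls. So for a small fixed $\rho$, the mean of $\e_j\circ r$ over the ball of radius $\rho R_j$ in $V(c')$ tends to zero. If $y,y'\in V(c')$ and $d(y,y')\leq\rho T_j$, then
$$\|\ell(ry-ry')\|_p\leq d_p(y,y')+T_j\e_j(ry)+O(1).$$
The same chain argument, run in the convex cone $V(c')$, gives $\|\ell h^{-1}y\|_p\leq d_p(0,y)$ for $y\in\mathrm{Cone}(c')$ near $0$. By (\ref{cone}), $f_*c$ is a union of chambers, so the claim is proved.

\medskip
The equalities in (\ref{short}) show that each $L_k$ is a Lagrangian. The inequality bounds the Tits angle between $L_k$ and $L_{k+1}$, giving $\delta(L_k,L_{k+1})\leq1$. Since $\phi$ is injective, the first statement follows.

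In the second statement, the images under $h$ of $0$ and of the relevant points $-\eta H_k$ lie in a flat. They span a simplex congruent to the one with vertices $0$ and $-\eta\ell H_k$. In a CAT(0) space, a point that is at least as close to each vertex of a flat simplex as a given point $y$ of the simplex must equal $y$, as one sees by projecting to the flat. So by (\ref{short}), $h$ is affine on $\mathrm{Cone}(\sigma)$ near the apex. Since $h$ is a homeomorphism onto $\mathrm{Cone}(f_*\sigma)$, we are done.
\end{proof}

By continuity, $\phi$ takes all of $U_k$ to Lagrangians, and it takes every incident pair in $U_k\times U_{k+1}$ to an adjacent pair.

\section{Proof of Theorem \ref{main}}\label{three}

We now use projective language, so that $U_1$ consists of points of $\PP^n$ and $U_2$ of lines. These sets need not be connected, and the next lemma is stated with this in mind.

\begin{lemma}\label{lines}
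\begin{enumerate}
\item Let $g$ be a continuous function on an open dense subset of $\R^m$. If $g$ agrees with a polynomial of degree at most $d$ on each of a dense set of affine lines, then $g$ is a polynomial of degree at most $d$.
\item Let $U\subset\PP^n$ be open and dense, and let $\lambda:U\to\PP^{m}$ be continuous. Suppose that $\lambda$ takes collinear triples to collinear triples, and takes a dense set of triples to non-collinear ones. Then $\lambda$ is induced by a linear map on an open dense set.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first statement, the divided difference of $g$ at any $d+2$ collinear points of its domain vanishes, by continuity. So $g$ is a polynomial of degree at most $d$ on each ball in its domain. The lines that meet two given balls show that the two polynomials agree.

For the second, take four generic coplanar points. Their M\"obius net, obtained by repeatedly joining points and intersecting lines, is countable. So it lies in $U$. No three of the four images are collinear. They are coplanar, as one sees from the image of a diagonal point. By induction, $\lambda$ agrees on the net with the injective projective map determined by the four points. The net is dense in its plane, so $\lambda$ is projective and injective on a generic plane.

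Fix a generic $v_0\in\R^{n+1}$ and $0\neq u_0\in\lambda[v_0]$. For $x$ in an open dense set there is a unique $Tx\in\lambda[x]$ with $u_0+Tx\in\lambda[v_0+x]$, and it depends continuously on $x$. The map $T$ is linear on a generic three-dimensional subspace containing $v_0$. So it is linear by the first statement.
\end{proof}

\subsection{Proposition \ref{normal} for $n\geq3$}

For $p,p'\in U_1$ we have $\delta(\phi p,\phi p')\leq2$. Indeed, for a dense set of pairs both Lagrangians are adjacent to $\phi(l)$, where $l=pp'$. For almost every pair, Proposition \ref{generic} shows that $\phi(p)\cap\phi(l)$ and $\phi(p')\cap\phi(l)$ lie in the images of the edges $(p,l)$ and $(p',l)$. These images meet only in $\phi(l)$, so the two hyperplanes of $\phi(l)$ are different. By (\ref{delta}), centered at $\phi(l)$, it follows that $\delta(\phi p,\phi p')=2$. This therefore holds on an open dense set of pairs.

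\step{A common neighbor.} Let $I$ be an isotropic subspace of dimension $n-2$. The Lagrangians containing $I$ form a $3$-manifold. No open subset of $U_1$ maps into it. Otherwise an open subset of $U_2$ would too, because a common neighbor of two Lagrangians with $\delta=2$ contains their intersection. That is impossible, since $\phi$ is continuous and injective and $\dim U_2=2n-2>3$.

So a dense set of triples in $U_1$ have images $L_1,L_2,L_3$ with
\begin{equation}\label{triple}
\delta(L_1,L_2)=2,\qquad L_3\not\supset I=L_1\cap L_2.
\end{equation}
Fix one, and let $M=I+(L_3\cap I^\perp)$. Every Lagrangian $L\supset I$ satisfies $\delta(L_3,L)=\delta(L_3,M)+\delta(M,L)$. Taking $L=L_1,L_2$ shows that $M$ is adjacent to all three $L_i$. Move $M$ to $[0,0]$. Then $L_i=[\lambda_i,q_i]$, and the lines $\lambda_1,\lambda_2,\lambda_3$ are independent by (\ref{triple}).

Let $p\in U_1$ and $\phi(p)=[\Lambda,q]$. Since $\delta(\phi p,L_i)\leq2$ for each $i$, formula (\ref{delta}) leaves two possibilities:
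\begin{itemize}
\item $\dim\Lambda\leq1$;
\item $\Lambda=\lambda_1\oplus\lambda_2\oplus\lambda_3$, and $q$ restricts to $q_i$ on each $\lambda_i$.
\end{itemize}
The second occurs on an open set of points $p$, and the forms $q$ it allows make up an affine $3$-space. If this open set were non-empty, invariance of domain would give $n=3$ and an open set of forms. Two of them would differ by a form of rank three, contradicting $\delta\leq2$.

Thus, after removing at most one point from $U_1$, we have $\phi(p)=[\lambda(p),q_p]$ with $\lambda(p)\in\PP^{n-1}$.

\step{The map on points.} A generic line $l$ contains two points with different values of $\lambda$, and $\phi(l)\neq M$. By (\ref{delta}), $\phi(l)=[\Lambda,q]$, where $\Lambda$ is two-dimensional, $\lambda(p)\subset\Lambda$, and $q$ restricts to $q_p$ for all $p\in l\cap U_1$. By continuity $\lambda$ preserves collinearity. By (\ref{triple}) it takes a dense set of triples to non-collinear ones.

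Lemma \ref{lines} shows that $\lambda$ comes from a linear map $T:\R^{n+1}\to\R^n$. It also shows that $B(x)=q_{[x]}(Tx)$ is a quadratic form on $\R^{n+1}$.

Now we use injectivity once more. The image of $\phi$ on points lies in a manifold of dimension $\mathrm{rank}\,T$. So $T$ is onto, and its kernel is a line $\R v$. For generic $x$, the polynomial $t\mapsto B(x+tv)$ is injective on an open dense subset of $\R$, so it has degree exactly one. In suitable coordinates, then, $T=\pi$ and $B=tx_1+B_0(x)$. An isometry of $Y$ removes $B_0$, and $\phi=\phi_0$ on an open dense set of points.

\step{The other subspaces.} Suppose that $\phi=\phi_0$ on generic subspaces of dimension $k$, and let $W$ be generic of dimension $k+1\leq n$. Then $\phi(W)=[\Lambda,q]$ is adjacent to $\phi_0(W')$ for a dense set of hyperplanes $W'\subset W$.

If $\dim\Lambda\leq k$, then (\ref{delta}) gives $\Lambda\subset\pi W'$ for all of them. This means $\phi(W)=M$, which happens for at most one $W$. Otherwise each $\pi W'$ is a hyperplane of $\Lambda$ on which $q=tx_1$, and so $\phi(W)=\phi_0(W)$. By continuity this holds on an open dense set. \rule{2mm}{2mm}

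\subsection{Proposition \ref{normal} for $n=2$}

Here $\delta\leq 2$ is no restriction, so we must find the common neighbor differently. Identify Lagrangians in $\R^4$ with \emph{null points}, the points of the quadric in $\PP(\R^{2,3})$. Two distinct null points are adjacent when they are orthogonal. The other vertices of $\partial Y$ are the lines on the quadric, which we call \emph{photons}.

Three pairwise orthogonal null points lie on one photon, so photons form no triangles. A null point not on a photon $m$ is orthogonal to exactly one point of $m$, its \emph{projection} to $m$.

Call a vertex of $\partial X$ \emph{ordinary} if its image is a null point, and \emph{special} if its image is a photon. The \emph{length} of an edge $c$ is the number of edges in $f_*c$. It is even exactly when the two ends are of the same kind. Everything below is symmetric in points and lines of $\PP^2$.

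\step{Consequences of Lemma \ref{panel}.} Every edge of $\partial Y$ at a vertex $\phi(v)$ belongs to the embedded subdivision of $\partial X$. This gives three rules.
\begin{itemize}
\item[(a)] If $\phi(v)$ and $\phi(w)$ are incident, then $v$ and $w$ span an edge of length one.
\item[(b)] If a point $p$ and a line $l$ are ordinary and $\phi(p)\perp\phi(l)$, then they span an edge of length two.
\item[(c)] If points $p\neq p'$ are ordinary and $\phi(p)\perp\phi(p')$, then the line $pp'$ is special, and its image is the photon through $\phi(p)$ and $\phi(p')$.
\end{itemize}
By (b), all edges with ends in $U_1$ and $U_2$ have length two. Apartments of $\partial X$ are triangles in $\PP^2$, and a generic one has total length $12$. By Lemma \ref{cont} we get a fourth rule.
\begin{itemize}
\item[(d)] Every triangle has total length at most $12$.
\end{itemize}

\step{Projections to a special line.} Let $\nu$ be a special line. We regard $\beta_\nu$ as a homeomorphism from $\nu$ to the photon $\phi(\nu)$. For $l\in U_2$, let $e(l)$ be the total length of the two edges that join $\nu$ to $l$ through $\nu\cap l$. It is odd, so it is at least three. If $l,l'\in U_2$ meet in $U_1\setminus\nu$, then $e(l)+e(l')\leq8$ by (d).

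A generic line $l$ meets $U_1$ in a dense subset of $l$. If one such line has $e(l)\geq5$, then $e(l')=3$ on an open dense set. So in any case $e(l)=3$ for generic $l$. A path of length three from $\phi(\nu)$ to $\phi(l)$ passes through the projection of $\phi(l)$. By (a), $\phi(l)$ never lies on $\phi(\nu)$, so continuity gives
\begin{equation}\label{proj}
\mbox{the projection of $\phi(l)$ to $\phi(\nu)$ is $\beta_\nu(l\cap\nu)$, for all $l\in U_2$.}
\end{equation}
Call $\nu$ \emph{full} if $\phi(x)=\beta_\nu(x)$ for generic $x\in\nu$.

\begin{lemma}\label{meet}
Every special line is full, and the photons of any two special lines meet.
\end{lemma}
\begin{proof}
Suppose first that two full lines $\nu_0,\nu_0'$ have disjoint photons $m_0,m_0'$. Projection from $m_0$ to $m_0'$ is a homeomorphism. So there are three distinct points $x_i\in\nu_0$ and points $x_i'\in\nu_0'$ such that $\phi(x_i)\in m_0$ is orthogonal to $\phi(x_i')\in m_0'$. By (c), the lines $\nu_i=x_ix_i'$ are special.

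The span of $m_0$ and $m_0'$ has signature $(2,2)$. Its null points form a surface $\PP^1\times\PP^1$ with coordinates $(s,t)$, in which $m_0=\{t=0\}$ and $\phi(\nu_i)=\{s=s_i\}$. For a line $l$ near $\nu_0$, let $t_i(l)$ be the $t$-coordinate of $\beta_{\nu_i}(l\cap\nu_i)$. These are continuous functions that vanish at $\nu_0$.

If a null vector lies outside the span, its component in the span has non-zero square, of a sign independent of the vector. Its orthogonal hyperplane therefore cuts the surface in the graph of a M\"obius map $s\mapsto t$, whose orientation is independent of the vector. If it lies in the span, its projections to the $\phi(\nu_i)$ all have the same $t$-coordinate. So by (\ref{proj}), for $l\in U_2$ the three numbers $t_i(l)$ are either equal or in one fixed cyclic order.

On the other hand, take an affine chart of the dual plane centered at $\nu_0$. Since $\beta_{\nu_i}$ is a homeomorphism, $t_i$ has near the origin the sign of a linear form $\xi_i$, whose kernel consists of the lines through $x_i$. The three forms satisfy a relation $\sum a_i\xi_i=0$ with all $a_i\neq0$, and after renumbering $a_1a_3>0$. Along $\xi_2=0$ we then have $t_1<t_2<t_3$ on one side of the origin and $t_3<t_2<t_1$ on the other. Both cyclic orders thus occur on open sets, and hence on $U_2$. This contradiction shows that the photons of full lines meet. The same holds for full special points.

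Now let $\nu$ be any special line. For generic $x\in\nu$, a generic line $l$ through $x$ has $e(l)=3$. If the edge $(\nu,x)$ has length one, then $\phi(x)=\beta_\nu(x)$. If not, it has length two and the generic edges $(x,l)$ have length one. Then $x$ is a full special point whose photon meets $\phi(\nu)$ at $\beta_\nu(x)$. The photons of two such points would form a triangle with $\phi(\nu)$. So there is at most one, and $\nu$ is full.
\end{proof}

\begin{lemma}\label{exist}
If $p\in U_1$ lies on a line of $U_2$, then $p$ lies on a special line.
\end{lemma}
\begin{proof}
First we note that every ordinary line $l$ satisfies $\phi(l\cap U_1)\perp\phi(l)$. To see this, complete $l$ to a triangle by two generic lines that meet it in $U_1$. By (d), the two edges at $l$ have even lengths with sum at most four, so both have length two. This proves the assertion on a dense subset of $l\cap U_1$, and continuity does the rest.

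Suppose that all lines through $p$ are ordinary. By (c), no other point of $\phi(U_1)$ is orthogonal to $\phi(p)$. For $l\ni p$, the null point $\phi(l)$ is then the projection of $\phi(p')$ to the photon $\beta_p(l)$, for any $p'\neq p$ in $l\cap U_1$. Hence $\phi$ is continuous on the whole circle of lines through $p$.

On this circle we can represent $\phi(l)$ continuously by vectors, by requiring that their classes in $\phi(p)^\perp/\phi(p)\simeq\R^{1,2}$ lie on a fixed section of the future light cone. We also represent $\phi$ continuously by vectors on a disc $B\subset U_1$ around $p$.

For $p'\in B\setminus\{p\}$, rule (b) shows that the function $l\mapsto\langle\phi(p'),\phi(l)\rangle$ has exactly one zero on the circle. So it does not change sign. Since $B\setminus\{p\}$ is connected, the sign is independent of $p'$, and we may assume that
\begin{equation}\label{sign}
\langle\phi(p'),\phi(l)\rangle\geq0\quad\mbox{for all } p'\in B,\ l\ni p.
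\end{equation}

Fix $l\in U_2$ through $p$. Put $v_1=\phi(p)$ and $v_2=\phi(l)$, and choose $w_1,w_2$ spanning an isotropic plane with $\langle v_i,w_j\rangle$ equal to $1$ for $i=j$ and $0$ otherwise. Send a flag $(p',l')$ near $(p,l)$ to the photon through $\phi(p')$ and $\phi(l')$. This is a continuous injection between $3$-manifolds, so it is a homeomorphism onto an open set. For small $t>0$, the photon spanned by $v_1-tw_2$ and $v_2+tw_1$ therefore contains a vector $\phi(p')$ close to $v_1$. Such a vector pairs negatively with $v_2$, contradicting (\ref{sign}).
\end{proof}

\step{Two common neighbors.} By Lemma \ref{exist}, the special lines cover an open dense set. By Lemma \ref{meet} their photons meet pairwise, and so they all pass through one null point $z_0$. By fullness and continuity, $\phi=\beta_\nu$ on $\nu\cap U_1$ for each special line $\nu$. Hence $\phi(U_1)\subset z_0^\perp$.

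The vertex $z_0$ has infinite valence in the subdivision, so $z_0=\phi(p_0)$ for some vertex $p_0$. By (a), $p_0$ is a point lying on every special line. A generic line through $p_0$ is special and meets $U_1$ in a dense subset. Since $\beta_{p_0}$ and the maps $\beta_\nu$ are homeomorphisms, $\phi(U_1)$ is dense in the set of null points of $z_0^\perp$. Dually, $\phi(U_2)\subset z_1^\perp$, where $z_1$ is the image of a line. In particular $z_0\neq z_1$.

We claim that $z_0\perp z_1$. If not, take null vectors $a,b\in z_0^\perp$ with $\langle a,b\rangle\langle b,z_1\rangle\neq0$. The Gram determinant of $a,b,z_1$ is $2\langle a,b\rangle\langle a,z_1\rangle\langle b,z_1\rangle$. Adding a multiple of $z_0$ to $a$ gives it either sign. So we can arrange that the orthogonal complement of $a,b,z_1$ is a definite plane. This is an open condition, so it holds for some $a=\phi(p)$ and $b=\phi(p')$ with $p,p'\in U_1$ and $pp'\in U_2$. But then $\phi(pp')$ is a null point in that plane, a contradiction.

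\step{The normal form.} The spaces $E=z_0^\perp/z_1$ and $E^*=z_1^\perp/z_0$ are three-dimensional and in perfect duality. Away from the photon $z_0z_1$, the null points of $z_0^\perp$ inject into $\PP(E)$, and those of $z_1^\perp$ inject into $\PP(E^*)$. The preimages of this photon in $U_1$ and $U_2$ are nowhere dense, for dimension reasons.

So $\phi$ gives a continuous injection from an open dense subset of $\PP^2$ to $\PP(E)$. It is open, and it preserves collinearity because incident pairs go to orthogonal pairs. By Lemma \ref{lines} it is projective. The map on lines must then be the dual projective map.

The group $O(2,3)$ is transitive on pairs $(z_0,z_1)$ of distinct orthogonal null points. So any two maps with the properties used in this last step differ by isometries of $X$ and $Y$. The map $\phi_0$ has these properties, with $z_0=[0,0]$ and $z_1=[\{x_1=0\},0]$. This proves Proposition \ref{normal}. \rule{2mm}{2mm}

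\subsection{From the boundary to the space}

Let $f$ and $f'$ satisfy (\ref{qi}), and normalize both as in Proposition \ref{normal}. For a flag $(W_k)$ in the domain of $\phi_0$, the Lagrangians $\phi_0(W_k)$ satisfy $\delta=|j-k|$. They also lie in an apartment, because subtracting the form of $\phi_0(W_n)$ turns them into the $[\pi W_k,0]$. So Proposition \ref{generic} gives $f_*c=f'_*c$ for a set of chambers $c$ of full measure in an open dense set.

It follows that $f_*\partial F=f'_*\partial F$ for a dense set of flats $F$. For these, $f'(F)$ lies within $D$ of $f(F)$ by (F2). By continuity the same holds for every flat.

Fix two flats $F_1,F_2$ through $o$ with disjoint boundaries, and let $x=go$. There are points $x_i\in gF_i$ with $d(f'(x),f(x_i))\leq D$. By (\ref{qi}), $d(x_1,x_2)$ is bounded in terms of $D$ and $\kappa$. The two flats diverge, so $d(x,x_1)$ is bounded too, and hence so is $d(f(x),f'(x))$. Taking for $f'$ the normalization of $f_0$ proves Theorem \ref{main}. \rule{2mm}{2mm}

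\section{Application: split spaces of equal rank}\label{four}

\noindent{\bf Proof of Theorem \ref{split}.} For irreducible spaces of equal rank $n\geq5$, Fisher and Whyte \cite[Section 1]{FW} prove that every quasi-isometric embedding is a bounded distance from a totally geodesic one, unless the domain has type $A_n$ and the target has type $B_n$, $C_n$ or $BC_n$. Totally geodesic embeddings are $AN$-maps. A split group does not have type $BC_n$, and type $C_n$ is Theorem \ref{main}. It remains to exclude type $B_n$.

If there were an embedding, $\Omega$ would be non-empty. Since $S$ is amenable, $\Omega$ would carry an ergodic $S$-invariant measure, and Proposition \ref{closed} would apply. The positive roots of $X$ cannot all be long, because $A_n$ is not a subsystem of $D_n$ for $n\geq4$.

A root of $B_n$ is short exactly when the sum of its coordinates is odd. So the short positive roots $x_i-x_j$ of $X$ correspond to the pairs of different colors in a two-coloring of $n+1$ indices. There are at least $n$ of them, and the sum of any two is a root of $B_n$. But no three positive roots of $A_n$ have all their pairwise sums in $A_n$. This contradicts Proposition \ref{closed}. \rule{2mm}{2mm}

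\medskip
When the root spaces of the target are larger, there is room for triangular shears like those in \cite{DP}, and the conclusion of Theorem \ref{main} fails.

\begin{prop}\label{example}
Let $Y$ be the symmetric space of $SO(2,4)$. Every Lipschitz function $k:\R\to\R$ defines a quasi-isometric embedding $f_k:X_2\to Y$. If $k$ is nowhere analytic, then $f_k$ is not a bounded distance from any $AN$-map.
\end{prop}
\begin{proof}
The roots of $Y$ have type $B_2$. The root spaces of $e_1$ and $e_2$ are abelian and can be identified with $\R^2$, so that the bracket between them is the inner product. Define an $AN$-map $\rho$ by sending generators of the two simple root spaces of $X_2$ to the first basis vectors of these two spaces. Let $Z$ be the second basis vector for $e_1$. It commutes with $\rho(N)$.

The group $\tilde S=\rho(S)\exp(\R Z)$ is quasi-isometrically embedded in $Y$, since an $A$-equivariant inclusion of uniformly exponentially distorted nilpotent groups induces a quasi-isometric embedding \cite[Section 2]{FW}. Let $x:N\to\R$ be the $\alpha_1$-coordinate, and for $u\in N$, $a\in A$ set
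$$f_k(ua)=\rho(u)\exp\big(k(x(u))Z\big)\rho(a).$$
The left-invariant form dual to $Z$ pulls back to $k'(x)\,e^{-\alpha_1(\log a)}dx$, which is bounded. So $f_k$ is a Lipschitz section of the homomorphism $\tilde S\to S$, and hence a quasi-isometric embedding.

Let $v$ be the endpoint of the ray $e^{-tH_1}o$, and let $v'$ be the endpoint of $\rho(e^{-tH_1})o'$. The orbit $Nv$ is open, and on it the boundary map of $f_k$ is
$$\phi(uv)=\rho(u)\exp\big(k(x(u))Z\big)v'.$$
The boundary map of an $AN$-map is equivariant for a conjugate of $S$, so it is analytic on an open dense set. Since $t\mapsto\exp(tZ)v'$ is an analytic embedding, the same property for $\phi$ would make $k$ analytic on an interval.
\end{proof}

\begin{thebibliography}{KLa}

\bibitem[DP]{DP} T. Dymarz and I. Peng, \emph{Bilipschitz maps of boundaries of certain negatively curved homogeneous spaces}, Geom. Dedicata 152 (2011).

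\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem[EF]{EF} A. Eskin and B. Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. 10 (1997).

\bibitem[FW]{FW} D. Fisher and K. Whyte, \emph{Quasi-isometric embeddings of symmetric spaces}, Geom. Topol. 22 (2018); arXiv:1407.0445.

\bibitem[KLa]{KLa} B. Kleiner and U. Lang, \emph{Higher rank hyperbolicity}, Invent. Math. 221 (2020).

\bibitem[KLe]{KLe} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997), 115--197.

\bibitem[LS]{LS} U. Lang and V. Schroeder, \emph{Quasiflats in Hadamard spaces}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997), 339--352.

\bibitem[M]{M} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

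\bibitem[N]{N} T. Nguyen, \emph{Quasi-isometric embeddings of symmetric spaces and lattices: reducible case}, arXiv:1810.09637.

\bibitem[Sh]{Sh} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004).

\end{thebibliography}
\end{document}
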